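\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{expl}[prop]{Example}
\newtheorem{rem}[prop]{\it Remark}
\newtheorem{emp}[prop]{}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\oH}{\overline{H}}
\newcommand{\oV}{\overline{V}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}

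\title[Boundedness of degenerate fibers]{Boundedness of degenerate fibers and Gorenstein indices of relative canonical models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that relative canonical models over curves have bounded fibers and bounded Gorenstein index, once the dimension and the volume of the general fiber are bounded. This extends the finiteness theorem of Artin and Winters to all dimensions. We also obtain a version over higher dimensional bases, a gap theorem for log discrepancies, and the existence of canonical models over discrete valuation rings of large residue characteristic.
\end{abstract}

\maketitle

\section{Introduction}

A one-parameter family of curves of genus $g\ge 2$ has two preferred limits. One is the stable limit, which exists only after a ramified base change. The other is the special fiber of the relative canonical model, which exists over the given base and may be non-reduced. Both vary in bounded families. For the second one this is the finiteness theorem of Artin and Winters \cite{AW}: up to chains of $(-2)$-curves, there are finitely many numerical types of degenerate fibers of genus $g$.

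Both limits exist in higher dimension. If $f\colon W\to Z$ is a fibration from a smooth variety to a smooth curve whose general fiber is of general type, then by \cite{BCHM} the \emph{relative canonical algebra}
\begin{equation}\label{eq:algebra}
R(W/Z)=\bigoplus_{m\ge 0}f_*\cO_W(mK_{W/Z})
\end{equation}
is finitely generated. The \emph{relative canonical model} $X=\Proj R(W/Z)$ has canonical singularities, and $K_X$ is ample over $Z$. Stable limits of given dimension and volume are bounded by \cite{Ale,Karu,HMX18}. To our knowledge, the corresponding problem for relative canonical models has remained open. The new difficulty is that $X$ need not be Gorenstein, so one has to bound its index. We solve this problem in all dimensions. Except in Theorem \ref{thm:mixed}, we work over an algebraically closed field of characteristic zero.

\begin{thm}\label{thm:main}
Let $d$ be a positive integer and let $v>0$. There is a positive integer $N=N(d,v)$ with the following property. Let $X\to Z$ be a relative canonical model over a smooth curve whose general fiber $F$ satisfies
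\[
\dim F=d\quad\text{and}\quad K_F^d\le v .
\]
Then $NK_X$ is Cartier and very ample over $Z$. Moreover, the scheme-theoretic fibers of all such morphisms form a bounded set.
\end{thm}

In particular, the number of components of a fiber and their multiplicities are bounded. For $d=1$, the degrees of the generators of \eqref{eq:algebra} are the subject of Reid's 1-2-3 conjecture, see \cite{Reid,Konno}. Theorem \ref{thm:main} gives a uniform bound for every $d$.

\begin{thm}\label{thm:generation}
In the setting of Theorem \ref{thm:main}, the relative canonical algebra is generated in degrees at most $(d+1)N+1$.
\end{thm}

Shokurov's ACC conjecture predicts that a singularity whose log discrepancies all exceed $1-\delta$ is canonical, for some $\delta>0$ depending only on the dimension. This is known in dimension three \cite{Jiang,LX}. Our second application is a gap theorem of this kind for degenerations, with $\delta$ depending also on the volume of the fiber.

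\begin{thm}\label{thm:gap}
There is a constant $\delta=\delta(d,v)>0$ with the following property. Let $X\to Z$ be a fibration onto a smooth curve such that $K_X$ is $\bQ$-Cartier and ample over $Z$. Assume that the general fiber $F$ is canonical of dimension $d$ with $K_F^d\le v$. If every divisor over $X$ has log discrepancy greater than $1-\delta$, then $X$ is canonical.
\end{thm}

In mixed characteristic, the minimal model program is available for schemes of dimension three and residue characteristic $p>5$ \cite{BMP,TY}. Our construction is uniform enough to produce canonical models in every dimension when $p$ is large.

\begin{thm}\label{thm:mixed}
There are integers $p_0$ and $N$, depending only on $d$ and $v$, with the following property. Let $\cO$ be a complete discrete valuation ring whose fraction field $K$ has characteristic zero and whose residue field is algebraically closed of characteristic $p>p_0$. Let $F$ be a geometrically integral projective $K$-variety of dimension $d$ with canonical singularities, such that $K_F$ is ample and $K_F^d\le v$. Then $F$ extends to a flat projective Cohen--Macaulay $\cO$-scheme $X$ with canonical singularities, on which $NK_X$ is Cartier and very ample.
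\end{thm}

Theorem \ref{thm:main} can be compared with several recent boundedness results. Birkar \cite{Bir} bounds the multiplicities of fibers of $\varepsilon$-lc Fano fibrations. Han, Qi and Zhuang \cite{HQZ} bound Cartier indices along the minimal model programs of a fixed pair of general type, through a lower bound on local volumes. Jiao \cite{Jiao} bounds $\varepsilon$-lc minimal modifications of projective space. In our situation, the local volumes of $X$ have no positive lower bound, because of the singularities $xy=t^k$. The index bound also fails if ``canonical'' is weakened to ``$\varepsilon$-lc'', already for $d=1$ (Example \ref{ex:epsilon}).

We deduce Theorem \ref{thm:main} from a structural statement, which holds over bases of any dimension.

\begin{thm}\label{thm:universal}
Let $d,\ell$ be positive integers and let $v>0$. There are finitely many fibrations $\cX_i\to B_i$, with $B_i$ smooth, $\cX_i$ klt and $K_{\cX_i}$ ample over $B_i$, which have the following property.

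Let $W\to S$ be a fibration with $\dim S=\ell$, whose general fiber is of general type, of dimension $d$ and of volume at most $v$. Then there is a resolution $S'\to S$ such that the relative canonical model $X\to S'$ of $W$ is, \'etale locally on $S'$, a base change of some $\cX_i\to B_i$. Under this identification $K_{X/S'}$ is the pullback of $K_{\cX_i/B_i}$.
\end{thm}

Thus the Gorenstein index and the fibers of $X\to S'$ are bounded in terms of $d,\ell,v$. In contrast to stable reduction, the base is changed only birationally. Over a curve we get the following global consequence.

\begin{cor}\label{cor:global}
Let $W$ be a smooth projective variety with a fibration onto a curve of positive genus. Assume that the general fiber is of general type, of dimension $d$ and of volume at most $v$. Let $N=N(d,v)$ be as in Theorem \ref{thm:main}. Then $NK$ is Cartier on every minimal model of $W$, and $N^{d+1}\vol(K_W)\in\bZ$.
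\end{cor}

\begin{emp}[Strategy of the proof]\label{par:strategy}
We begin with the method used by Karu \cite{Karu} for stable limits. He applies weak semistable reduction \cite{AK} to a universal family, takes the canonical model over the whole base, and restricts it to curves. This requires an alteration of the base, and a given curve lifts to the alteration only after a ramified cover. We therefore keep only the birational part of \cite{AK}, which makes the universal family toroidal. Toroidal models of bounded families are also used in \cite{Bir}.

The pullback of this family to a curve is toroidal. It is usually not canonical, and its singularities depend on the orders of contact $\lambda_j$ of the curve with the boundary divisors $\{h_j=0\}$ of the base. These orders are unbounded. The first step (Section \ref{ss:bases}) is to remember only the residue of a large $\lambda_j$ modulo a fixed integer $q$. We substitute
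\[
h_j=s^{\mu_j}\tau_j^{\,q},
\]
where $s$ is a parameter on the curve and $\mu_j$ is bounded. Every curve then lifts without ramification to one of finitely many bases with coordinates $(s,\tau)$.

The main step (Section \ref{ss:simultaneous}) is to construct, over each of these bases, a single toroidal modification whose restrictions to all the lifted curves are canonical. It rests on a simple decomposition of lattice points, akin to Gomory's periodicity theorem in integer programming \cite{Gom}. Finally (Section \ref{ss:conclusion}), we take the ample model of this modification and restrict it by adjunction. All the objects involved are of finite type, so they spread out over a ring of integers. This gives Theorem \ref{thm:mixed} in Section \ref{s:mixed}.
\end{emp}

\section{Preliminaries}

\subsection{Notation and conventions}

Until Section \ref{s:mixed}, varieties are quasi-projective over an algebraically closed field $k$ of characteristic zero. We use the terminology of \cite{KM}. A \emph{fibration} is a surjective projective morphism of normal varieties with connected fibers. Resolutions are projective. For a morphism $Y\to B$ and a $B$-scheme $S$, we write $Y_S=Y\times_BS$.

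The log discrepancy of a divisor $E$ over $X$ is denoted by $A_X(E)$. Thus $X$ is canonical if $A_X(E)\ge1$ for all $E$. The volume of a variety of general type is the volume of the canonical divisor of a smooth projective model. A set of projective schemes is \emph{bounded} if all its members occur as fibers of one projective morphism between schemes of finite type.

\subsection{Relative canonical models}

A fibration $X\to S$ with $S$ smooth is a \emph{relative canonical model} if $X$ is canonical and $K_X$ is ample over $S$. By \cite{BCHM}, every fibration over $S$ whose general fiber is of general type is birational over $S$ to a unique relative canonical model. Its formation commutes with \'etale base change.

\begin{expl}\label{ex:epsilon}
Consider a stable curve of genus three consisting of a rational curve $R$ and three elliptic tails. Smooth it so that the total space has the equation $xy=t^n$ at one node and is smooth at the other two. On the minimal resolution, $R$ is a $(-3)$-curve which meets the end of a chain of $n-1$ curves of self-intersection $-2$. Contract these $n$ curves to obtain $X\to Z$. Then $K_X$ is ample over $Z$, and the contracted curves have log discrepancies
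\[
\frac{n+i}{2n+1},\qquad 1\le i\le n .
\]
Hence $X$ is $\frac12$-lc and has Gorenstein index $2n+1$. In particular, $\delta\le\frac12$ in Theorem \ref{thm:gap} for $d=1$ and $v\ge 4$.
\end{expl}

The next lemma lets us restrict ample models. The argument is familiar from proofs of the invariance of plurigenera, cf.\ \cite[Section 4]{HMX13}.

\begin{lem}\label{lem:restriction}
Let $Y\to B$ be a fibration such that $B$ is smooth, $Y$ is klt and $K_Y$ is big over $B$. Let $Y\dashrightarrow\cX$ be the ample model of $K_Y$ over $B$. Let $S\subseteq B$ be a smooth subvariety of codimension $e$. Assume that $Y_S$ has codimension $e$ in $Y$ and is normal with canonical singularities.

Then $\cX_S\to S$ is the relative canonical model of $Y_S$, and $K_{\cX_S/S}=K_{\cX/B}|_{\cX_S}$. A section of $mK_{\cX/B}$ and the corresponding section of $mK_{Y/B}$ restrict to the same rational pluricanonical form on $\cX_S$ and on $Y_S$.
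\end{lem}

\begin{proof}
The ample model exists by \cite[Theorem 1.2]{BCHM}. The statement is local near a point of $S$, so we may choose smooth varieties
\[
B=B_0\supset B_1\supset\dots\supset B_e=S,
\]
each a principal divisor in the previous one. Put $Y_i=Y_{B_i}$ and $\cX_i=\cX_{B_i}$. Near $Y_S$, each $Y_i$ is a complete intersection in the Cohen--Macaulay variety $Y$, and it is normal by descending induction. The variety $Y$ is smooth at the smooth points of $Y_i$, so $K_{Y_i}=K_Y|_{Y_i}$ is $\bQ$-Cartier. By inversion of adjunction \cite[Theorem 5.50]{KM} and descending induction, the pairs $(Y_i,Y_{i+1})$ are plt near $Y_S$. After shrinking $B$, all this holds everywhere. Each $Y_i$ is normal and connected, hence irreducible.

We show by induction on $i$ that $\cX_i$ is a normal variety birational to $Y_i$ over $B_i$, that $K_{\cX_i}=K_\cX|_{\cX_i}$, and that
\begin{equation}\label{eq:compare}
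A_{\cX_i}(E)\ge A_{Y_i}(E)\quad\text{for every divisor $E$ over $Y_i$.}
\end{equation}
For $i=0$ this is a property of the ample model. Assume it for $i$. The divisors $Y_{i+1}$ and $\cX_{i+1}$ are defined by the same function, so \eqref{eq:compare} gives
\[
A_{\cX_i,\cX_{i+1}}(E)\ge A_{Y_i,Y_{i+1}}(E).
\]
The right hand side is positive, except for $E=Y_{i+1}$, where it is zero. A component of multiplicity $n$ of the nonzero Cartier divisor $\cX_{i+1}$ has log discrepancy $1-n$. Therefore $\cX_{i+1}$ is reduced and irreducible, it is the birational transform of $Y_{i+1}$, and $(\cX_i,\cX_{i+1})$ is plt. By \cite[Proposition 5.51]{KM} the variety $\cX_{i+1}$ is normal, and $K_{\cX_{i+1}}=K_\cX|_{\cX_{i+1}}$ by adjunction.

On a common resolution, the pullback of $K_{Y_i}+Y_{i+1}$ minus the pullback of $K_{\cX_i}+\cX_{i+1}$ is effective, and it does not contain the transform of $Y_{i+1}$. Restricting it to this transform gives \eqref{eq:compare} for $i+1$.

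For $i=e$ we find that $\cX_S$ is canonical and that $K_{\cX_S}$ is ample over $S$. The last assertion holds because, at each step, both restrictions are residues along the same divisorial valuation.
\end{proof}

\subsection{Toroidal morphisms}\label{ss:toroidal}

A \emph{toroidal variety} $(V,\Sigma)$ is a toroidal embedding without self-intersection, with reduced boundary $\Sigma$. Its \emph{interior} is $V^\circ=V\setminus\Sigma$. Each stratum of codimension $c$ has an associated rational cone of dimension $c$, and the lattice points $w$ of these cones give valuations $\ord_w$. Toroidal morphisms are the log smooth ones. We use the following standard facts, see \cite[Chapter II]{KKMS}, \cite{AK} and \cite{Kato}.

\begin{enumerate}
\item[(T1)] The variety $V$ is normal and Cohen--Macaulay, $K_V+\Sigma$ is Cartier, and $(V,\Sigma)$ is lc. Every $\ord_w$ has log discrepancy zero for this pair. The $\bQ$-Cartier $\bQ$-divisors $D$ supported on $\Sigma$ correspond to the functions $w\mapsto\ord_w(D)$ that are rational and linear on each cone.
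\item[(T2)] Compatible subdivisions of the cones give proper birational toroidal modifications. Such a modification is projective if the subdivision consists of the domains of linearity of a concave rational piecewise linear function. The variety $V$ is smooth along a stratum if and only if its cone is spanned by a lattice basis. Toroidal resolutions exist.
\item[(T3)] A toroidal morphism maps each stratum smoothly to a stratum.
\item[(T4)] Let $V\to H$ be toroidal, and let $B\to H$ be any morphism of toroidal varieties which maps $B^\circ$ to $H^\circ$. Then the normalization of the closure of $V^\circ\times_{H}B^\circ$ in $V\times_HB$ is toroidal over $B$. Its cones are faces of the fiber products of the cones of $V$ and $B$ over those of $H$, with the fiber product lattices.
\end{enumerate}
The scheme in (T4) is the fiber product in the category of fine saturated log schemes. We call it the \emph{toroidal pullback}.

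\begin{defn}
A \emph{chart} is an equidimensional toroidal fibration $V\to H$, where $H$ has \'etale coordinates $h_1,\dots,h_e$ and boundary $\{h_1\cdots h_e=0\}$.
\end{defn}

For a cone $\sigma$ of $V$, define $\pi\colon\sigma\to\bR^e_{\ge0}$ by $\pi_j(x)=\ord_x(h_j)$. Let $\epsilon_1,\dots,\epsilon_e$ be the standard basis of $\bR^e$. By \cite[Lemma 4.1]{AK}, equidimensionality means that $\pi$ maps cones onto faces. Hence the primitive generator $x_\rho$ of a ray $\rho$ satisfies
\begin{equation}\label{eq:rays}
\pi(x_\rho)=0\qquad\text{or}\qquad\pi(x_\rho)=m_\rho\epsilon_j
\end{equation}
for some $j$ and some positive integer $m_\rho$. In the second case we say that $\rho$ \emph{lies over} $j$.

\begin{lem}\label{lem:charts}
Given $d$ and $v$, there are finitely many charts, with generic fibers of general type, which have the following property. For every $W\to S$ as in Theorem \ref{thm:universal}, there is a resolution $S'\to S$ such that each closed point $z\in S'$ has a neighborhood $U$ with a morphism $\gamma\colon U\to H$ to the base of one of the charts, satisfying:
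\begin{enumerate}
\item each $\gamma^*h_j$ is a unit times a monomial in \'etale coordinates $s_1,\dots,s_\ell$ on $U$ that vanish at $z$;
\item the generic fiber of $V_U\to U$ is birational over $k(S)$ to that of $W\to S$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{HM,Tak,Tsu}, there is an integer $m=m(d)$ such that the $m$-th pluricanonical map of every smooth projective $d$-fold of general type is birational. The generic fiber of $W\to S$ is therefore birational, over $k(S)$, to a nondegenerate geometrically integral subvariety of degree at most $m^dv$ in a projective space. Such subvarieties are parametrized by a finite type subscheme of a union of Hilbert schemes, defined over $\bQ$. By Noetherian induction, it is enough to treat the $k(S)$-points of a dense open subset $H^*$ of a given integral closed subscheme of this parameter space.

If the generic fiber of the universal family over this subscheme is not of general type, then by \cite{Siu} we can choose $H^*$ so that no fiber is of general type. There is then nothing to prove. Otherwise, compactify the family and apply \cite[Theorem 2.1 and Proposition 4.4]{AK}. These results say that, after projective birational modifications of the total space and the base, it becomes an equidimensional toroidal fibration $\oV\to\oH$ with $\oH$ smooth and projective.

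Cover $\oH$ by finitely many open sets $H$ with \'etale coordinates $h_1,\dots,h_e$, some of which define the boundary. Add the remaining coordinate divisors to the boundary of $H$, and their preimages to the boundary of $V=\oV_H$. This only multiplies the local toric models by affine spaces, so $V\to H$ is a chart. Choose $H^*$ inside the interiors of all these $H$, and so small that the modifications are birational on each fiber over it.

A $k(S)$-point of $H^*$ is a rational map $S\dashrightarrow\oH$. Choose a resolution $S'$ on which it becomes a morphism, and on which the preimage of $\oH\setminus H^*$ is a simple normal crossing divisor. Then (1) and (2) hold.
\end{proof}

\section{Boundedness}

We now carry out the three steps described in \ref{par:strategy}. In Sections \ref{ss:bases} and \ref{ss:simultaneous} we fix $\ell$ and a chart $V\to H$ of relative dimension $d$.

\subsection{Finitely many bases}\label{ss:bases}

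Let $q$ be a positive integer divisible by all the $m_\rho$ in \eqref{eq:rays}. Let $n\ge1$ be an upper bound for the number of rays of a cone of $V$, and put
\[
C=nq .
\]
Consider the tuples $\mu=(\mu_1,\dots,\mu_e)$ of vectors $\mu_j=(\mu_{j1},\dots,\mu_{j\ell})\in\bZ^\ell$ with $0\le\mu_{ji}<C+q$. There are finitely many of them. For each $\mu$ define
\begin{equation}\label{eq:base}
B=B_\mu=\bigl\{\,h_j=s^{\mu_j}\tau_j^{\,q}\ \ (1\le j\le e)\,\bigr\}\subseteq H\times\bA^\ell_s\times\bA^e_\tau .
\end{equation}
This scheme is \'etale over $\bA^\ell\times\bA^e$, and we give it the boundary $\{s_1\cdots s_\ell\,\tau_1\cdots\tau_e=0\}$. If it is disconnected, we treat each component separately. Each component dominates $H$.

\begin{defn}\label{def:admissible}
Let $B'\to B$ be \'etale. A smooth subvariety $S\subseteq B'$ is \emph{admissible} if $s_1,\dots,s_\ell$ are \'etale coordinates on $S$, and $S$ is defined by equations
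\[
\tau_j=g_j\quad(1\le j\le e),\qquad g_j=(\text{unit})\cdot s^{\kappa_j},
\]
where the vectors $\kappa_j\in\bZ_{\ge0}^\ell$ satisfy
\begin{equation}\label{eq:admissible}
\kappa_{ji}>0\ \Longrightarrow\ \mu_{ji}\ge C .
\end{equation}
\end{defn}

Note that no upper bound is imposed on the $\kappa_j$.

\begin{lem}\label{lem:lift}
Let $\gamma\colon U\to H$ and $z\in U$ be as in Lemma \ref{lem:charts}. Then for some $\mu$, an \'etale neighborhood of $z$ is isomorphic over $H$ to an admissible subvariety of an \'etale $B_\mu$-scheme.
\end{lem}

\begin{proof}
Write $\gamma^*h_j=u_js^{\lambda_j}$ with $u_j$ a unit. If $\lambda_{ji}<C$, put $\mu_{ji}=\lambda_{ji}$. Otherwise let $\mu_{ji}$ be the integer in $[C,C+q)$ that is congruent to $\lambda_{ji}$ modulo $q$. Then $\lambda_j=\mu_j+q\kappa_j$, where the $\kappa_j\in\bZ^\ell_{\ge0}$ satisfy \eqref{eq:admissible}.

On a connected \'etale neighborhood $S$ of $z$, choose $q$-th roots of the $u_j$ and put $g_j=u_j^{1/q}s^{\kappa_j}$. The morphism $(\gamma,s,g)\colon S\to B_\mu$ gives a section of $B'=B_\mu\times_{\bA^\ell}S$ over $S$. The subscheme $\{\tau=g\}$ of $B'$ is \'etale over $S$, so this section is one of its connected components. It remains to remove the other components from $B'$.
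\end{proof}

\subsection{A simultaneous canonical modification}\label{ss:simultaneous}

The following proposition is the heart of the proof.

\begin{prop}\label{prop:simultaneous}
There is a toroidal fibration $Y\to B$, obtained from the toroidal pullback of $V$ by a subdivision, such that:
\begin{enumerate}
\item $K_Y$ is $\bQ$-Cartier and $Y$ is klt;
\item for every admissible $S$, the scheme $Y_S$ has dimension $d+\ell$, is normal and toroidal, and has canonical singularities.
\end{enumerate}
\end{prop}

Let $V_\mu\to B$ denote the toroidal pullback. By (T4), its cones are faces of the cones
\[
\sigma_\mu=\bigl\{(x,a,b)\in\sigma\times\bR^\ell_{\ge0}\times\bR^e_{\ge0}\ \bigm|\ \pi_j(x)=\langle\mu_j,a\rangle+qb_j\text{ for all }j\bigr\},
\]
where $\sigma$ is a cone of $V$. The lattice points are those for which $x$, $a$ and $b$ are integral. At a point $w=(x,a,b)$ we have $a_i=\ord_w(s_i)$ and $b_j=\ord_w(\tau_j)$. Each ray $\rho$ of $\sigma$ that lies over $j$ gives a primitive lattice point
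\[
w_\rho=\Bigl(\frac{q}{m_\rho}x_\rho,\ 0,\ \epsilon_j\Bigr)\in\sigma_\mu .
\]

\begin{lem}\label{lem:lattice}
\leavevmode
\begin{enumerate}
\item Every ray of $\sigma_\mu$ lies in the face $\{b=0\}$ or is generated by some $w_\rho$.
\item Let $\kappa_1,\dots,\kappa_e$ satisfy \eqref{eq:admissible}. Let $w=(x,a,b)$ be a nonzero lattice point of $\sigma_\mu$ with $b_j=\langle\kappa_j,a\rangle$ for all $j$. Then there is a nonzero lattice point $w'\in\sigma_\mu\cap\{b=0\}$ such that $w-w'\in\sigma_\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $w=(x,a,b)\in\sigma_\mu$, write $x=\sum c_\rho x_\rho$ with real numbers $c_\rho\ge0$. Then
\begin{equation}\label{eq:mass}
\sum_{\rho\text{ over }j}c_\rho m_\rho=\langle\mu_j,a\rangle+qb_j .
\end{equation}
If $b_j>0$, then $c_\rho>0$ for some $\rho$ over $j$. Hence $w-\theta w_\rho\in\sigma_\mu$ for small $\theta>0$, which proves (1).

For (2) we may assume that $b\ne0$, and then $a\ne0$. If $b_j>0$, there is an index $i$ with $\kappa_{ji}>0$ and $a_i\ge1$. Thus
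\begin{equation}\label{eq:large}
b_j>0\ \Longrightarrow\ \langle\mu_j,a\rangle\ge C=nq .
\end{equation}
Choose $j$ with $b_j>0$. The sum in \eqref{eq:mass} has at most $n$ terms, so $c_\rho m_\rho\ge q$ for some $\rho$ over $j$. Therefore $w-w_\rho$ is a lattice point of $\sigma_\mu$. It has the same component $a$ and a smaller component $b$, so it still satisfies \eqref{eq:large}. Repeating this step, we reach a lattice point with $b=0$. It is nonzero because $a\ne0$.
\end{proof}

We use the lattice points with $b=0$ to define the subdivision. For a cone $\Gamma$ of $V_\mu$, let $\Gamma^+$ be the set of nonzero lattice points of $\Gamma\cap\{b=0\}$. For $w\in\Gamma$ put
\[
\psi(w)=\max\Bigl\{\sum c_i\ \Bigm|\ c_i\ge0,\ w_i\in\Gamma^+,\ w-\sum c_iw_i\in\Gamma\Bigr\}.
\]
By Gordan's lemma, finitely many elements of $\Gamma^+$ suffice here. The value $\psi(w)$ depends only on the smallest face of $\Gamma$ that contains $w$, so these functions are compatible with passing to faces. By linear programming duality,
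\[
\psi(w)=\min_{\phi\in Q}\phi(w),\qquad Q=\{\phi\in\Gamma^\vee\mid\phi\ge1\text{ on }\Gamma^+\}.
\]
Thus $\psi$ is concave and rational piecewise linear, and its domains of linearity form the normal fan of the full-dimensional polyhedron $Q$. Let
\[
Y\longrightarrow V_\mu
\]
be the projective toroidal modification given by this subdivision.

The rays of $Y$ correspond to the facets of the polyhedra $Q$. A facet is given either by $\phi(w)=1$ for some $w\in\Gamma^+$, or by $\phi(w)=0$ for a generator $w$ of a ray of $\Gamma$. In the first case $w$ is primitive. In the second case $w$ cannot lie in $\{b=0\}$. By Lemma \ref{lem:lattice}(1), the primitive generator $w$ of a ray of $Y$ is therefore of one of two types:
\begin{enumerate}
\item[(I)] $b(w)=0$ and $\psi(w)=1$;
\item[(II)] $a(w)=0$, $b(w)=\epsilon_j$ for some $j$, and $\psi(w)=0$.
\end{enumerate}
Let $D\subseteq Y$ be the sum of the boundary divisors of type (I). By (T1), $D$ is $\bQ$-Cartier and $\ord_w(D)=\psi(w)$ for all $w$.

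\begin{proof}[Proof of Proposition \ref{prop:simultaneous}]
The boundary of $Y$ is $D+\dv(\tau_1\cdots\tau_e)$, which is $\bQ$-Cartier. Hence $K_Y$ is $\bQ$-Cartier, and $Y$ is klt by (T1). This proves (1).

Let $S\subseteq B'$ be admissible. We pull everything back to $B'$ and keep the same notation. The scheme $Y_S$ is defined by $e$ equations in the Cohen--Macaulay scheme $Y$, which has dimension $d+\ell+e$.

\medskip\noindent\emph{Step 1. The strata of $Y_S$.}
Let $O$ be a stratum of $Y$ which meets $Y_S$, and let $\Gamma$ be its cone. By (T3), $O$ maps smoothly to a stratum of $B$. Let $I$ and $J$ be the sets of indices for which $s_i$ and $\tau_j$ vanish on that stratum. Since it meets $S$, we have
\begin{equation}\label{eq:J}
J=\{j\mid\kappa_{ji}>0\text{ for some }i\in I\}.
\end{equation}
Its intersection with $S$ is smooth of dimension $\ell-|I|$, hence of codimension $e-|J|$ in the stratum. It follows that the scheme $O\cap Y_S$ is smooth and
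\begin{equation}\label{eq:dim}
\dim(O\cap Y_S)=d+\ell-(\dim\Gamma-|J|).
\end{equation}
By the description of the rays, $b$ maps $\Gamma$ onto $\bR^J_{\ge0}$. Writing $\Gamma_0=\Gamma\cap\{b=0\}$, we get
\[
\dim\Gamma-|J|\ge\dim\Gamma_0 .
\]
If $\Gamma\ne0$, then $\Gamma_0\ne0$. Indeed, otherwise all the rays of $\Gamma$ would be of type (II). This would give $I=\emptyset$ and $J\neq\emptyset$, contrary to \eqref{eq:J}.

Thus the boundary of $Y$ meets $Y_S$ in dimension at most $d+\ell-1$, and this intersection is contained in $D$. Therefore $Y_S$ is a complete intersection in $Y$ of dimension $d+\ell$. In particular it is Cohen--Macaulay, and its intersection with the interior of $Y$ is smooth and dense.

\medskip\noindent\emph{Step 2. Normality.}
Suppose that the dimension in \eqref{eq:dim} equals $d+\ell-1$. Then $\dim\Gamma=|J|+1$, and $\Gamma_0$ is a ray. Its primitive generator $w_0$ spans the kernel of $b$ on the linear span of $\Gamma$. For each $j\in J$ there is exactly one ray generator $w_j$ of $\Gamma$ with $b(w_j)=\epsilon_j$, since two of them would differ by a multiple of $w_0$. The vectors $w_0$ and $w_j$ $(j\in J)$ form a lattice basis: for any lattice point $w$, the difference $w-\sum b_j(w)w_j$ is an integral multiple of $w_0$.

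Hence $Y$ is smooth along $O$, and $O$ is defined by the $\tau_j$ with $j\in J$ together with a local equation $y$ of $D$. Since $a(w_j)=0$ for $j\in J$, we have $a_i(w_0)>0$ for all $i\in I$. By \eqref{eq:J}, $y$ divides $g_j$ for every $j\in J$. We obtain an equality of schemes near $O$:
\[
Y_S\cap\{y=0\}=Y_S\cap O .
\]
The right hand side is smooth. So $Y_S$ is smooth along it, and $D$ restricts there to a reduced divisor. By Serre's criterion, $Y_S$ is normal.

\medskip\noindent\emph{Step 3. Log discrepancies.}
By Steps 1 and 2, $Y_S$ is the toroidal pullback of $Y$ to $S$, where $S$ has the boundary $\{s_1\cdots s_\ell=0\}$. Moreover, the boundary of $Y_S$ is exactly the $\bQ$-Cartier divisor $D|_{Y_S}$. By (T4), a primitive lattice point of a cone of $Y_S$ is a nonzero lattice point $w=(x,a,b)$ with $b_j=\langle\kappa_j,a\rangle$ for all $j$. By (T1) and Lemma \ref{lem:lattice}(2),
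\[
A_{Y_S}(\ord_w)=\ord_w(D|_{Y_S})=\psi(w)\ge1 .
\]
This applies to every exceptional divisor of a toroidal resolution of $Y_S$. Hence $Y_S$ is canonical.
\end{proof}

\subsection{From toroidal models to canonical models}\label{ss:conclusion}

We can now prove the theorems in characteristic zero.

\begin{proof}[Proof of Theorem \ref{thm:universal}]
Take the charts of Lemma \ref{lem:charts}. For each chart and each component $B$ of each $B_\mu$, let $Y\to B$ be given by Proposition \ref{prop:simultaneous}. Its generic fiber is of general type, so $K_Y$ is big over $B$. Let $\cX\to B$ be the ample model of $K_Y$. These are the required fibrations, and there are finitely many of them.

Given $W\to S$, choose $S'$ as in Lemma \ref{lem:charts}. By Lemma \ref{lem:lift}, every closed point of $S'$ has an \'etale neighborhood $U$ which is an admissible subvariety of an \'etale $B$-scheme, for one of these $B$. The variety $Y_U$ is birational over $U$ to the pullback of $W$. It has the expected dimension and canonical singularities by Proposition \ref{prop:simultaneous}. Lemma \ref{lem:restriction} now gives $X_U\cong\cX_U$ and identifies the relative canonical divisors.
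\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:universal} with $\ell=1$, so that $S'=S=Z$. Choose $N$ such that each $NK_{\cX_i}$ is Cartier and very ample over $B_i$. Both properties are preserved by base change and can be checked \'etale locally on $Z$. Finally, every fiber of $X\to Z$ is a fiber of some $\cX_i\to B_i$.
\end{proof}

\begin{rem}\label{rem:lct}
The construction also gives a constant $c=c(d,v)>0$ such that $(X,cX_z)$ is lc for every closed point $z\in Z$. Indeed, by Step 2 above, the multiplicities of the fiber of $Y_U$ over $z$ are among the finitely many numbers $a(w_0)$ with $w_0$ of type (I). By (T1), we can take for $c$ the reciprocal of their maximum on $Y_U$. By \eqref{eq:compare}, the same constant works on $X$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:generation}]
We may assume that $Z$ is affine with $K_Z\sim0$. Put $R_m=H^0(X,mK_X)$. Kawamata--Viehweg vanishing gives $H^i(X,mK_X)=0$ for $i>0$ and $m\ge2$, and all cohomology vanishes for $i>d$. So for $m\ge dN+2$, the sheaf $\cO_X(mK_X)$ is $0$-regular over $Z$ with respect to the very ample divisor $NK_X$. By \cite[Example 1.8.24]{Laz}, the map $R_m\otimes R_N\to R_{m+N}$ is surjective for these $m$.
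\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
We work over a small affine neighborhood of a point $z\in Z$, with uniformizer $t$. Let $X^c\to Z$ be the relative canonical model. We may assume that it agrees with $X$ away from $z$. A section of $mK_X$ has order at least $m(A_X(E)-1)>-m\delta$ along any divisor $E$ on a resolution. Since this order is an integer,
\begin{equation}\label{eq:lowdegree}
H^0(X,mK_X)=H^0(X^c,mK_{X^c})\quad\text{for }m\le1/\delta .
\end{equation}
Put $G(E)=A_{X^c}(E)-A_X(E)$. For a section $\omega$ of $mK_{X^c}$, viewed also as a section of $mK_X$, we have
\begin{equation}\label{eq:orders}
\ord_E(\dv_X\omega)=\ord_E(\dv_{X^c}\omega)+mG(E).
\end{equation}
Since $NK_{X^c}$ is globally generated, it follows that $G\ge0$. On a common resolution, $\sum G(E)E$ is the pullback of $K_X$ minus that of $K_{X^c}$, so it is nef over $X^c$. If $G$ vanishes on every component of $X^c_z$, then $G=0$ by the negativity lemma, and $X$ is canonical.

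Suppose instead that $G(E_0)>0$ for some component $E_0$ of $X^c_z$. Then $A_X(E_0)<1$, so $E_0$ is not a divisor on $X$. We claim that there is a section $\omega$ of $mK_{X^c}$, with $N\mid m$ and $0<m\le m_1(d,v)$, such that:
\begin{itemize}
\item $\omega$ does not vanish identically on $E_0$;
\item $\omega$ vanishes on the other components of $X^c_z$ and on $\operatorname{Sing}(X^c)\cap X^c_z$.
\end{itemize}
Indeed, by Theorem \ref{thm:universal} the divisor $NK_{X^c}$ embeds $X^c$ as a flat family in some $\bP^M_Z$, with $M$ and the Hilbert polynomial in a finite set. By uniform regularity, its ideal is generated in bounded degree. Since $X^c$ is normal, one of the Jacobian minors defining $\operatorname{Sing}(X^c)$ is nonzero on $E_0$. Here derivatives with respect to $t$ are included. The fiber has bounded degree, so some form of bounded degree vanishes on its other components but not on $E_0$. The product of these two forms proves the claim.

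Let $E$ be a component of $X_z$, so that $A_{X^c}(E)=1+G(E)$. If $G(E)=0$, then either $E$ is a component of $X^c_z$ different from $E_0$, or its center lies in $\operatorname{Sing}(X^c)$. In both cases $\ord_E(\dv_{X^c}\omega)\ge1$. If $G(E)>0$, then $G(E)\ge1/N$, and so $mG(E)\ge\max\{1,G(E)\}$. By \eqref{eq:orders} and Remark \ref{rem:lct}, we always have
\[
\ord_E(\dv_X\omega)\ge\tfrac12A_{X^c}(E)\ge\tfrac c2\ord_E(t).
\]
Thus $\omega^r/t$ is a section of $rmK_X$ for $r=\lceil2/c\rceil$. It has a pole along $E_0$. This contradicts \eqref{eq:lowdegree} if we take $\delta=1/(rm_1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $X\to Z$ be the relative canonical model. As $Z$ has positive genus, every rational curve on $X$ lies in a fiber. Hence $K_X$ is nef by the cone theorem, and $\vol(K_W)=K_X^{d+1}\in N^{-d-1}\bZ$. A minimal model of $W$ has rational singularities, so its rational map to $Z$ is a morphism. It therefore has a crepant morphism to $X$, and the result follows from Theorem \ref{thm:main}.
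\end{proof}

\section{Canonical models in mixed characteristic}\label{s:mixed}

The proof above uses the minimal model program only finitely many times. We now show that the resulting families can also be restricted to arithmetic curves. Take $k=\overline{\bQ}$ and $\ell=1$. From each $B_\mu$ we remove the divisors $\{\tau_j=0\}$ with $\mu_j<C$, which no admissible curve meets.

\subsection{The fibers of the ample model}

Let $\varphi\colon Y\dashrightarrow\cX$ be one of the ample models over $B$ constructed in Section \ref{ss:conclusion}. Let $\cX^*\subseteq\cX$ be the largest open subset on which $\varphi^{-1}$ is an open immersion. Replace $N$ by a multiple so that $NK_Y$ is also Cartier.

\begin{lem}\label{lem:dense}
Let $P\in B$ be a closed point.
\begin{enumerate}
\item If $P$ lies in the interior of $B$, then $\cX_P$ is the canonical model of $Y_P$, and it meets $\cX^*$.
\item If $s(P)=0$, then $\cX^*\cap\cX_P$ is dense in $\cX_P$. Moreover, $\cX\to B$ is flat along $\cX_P$, and $\cX_P$ is Cohen--Macaulay.
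\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $B$ is affine. Then $\varphi$ is defined by the sections of $NK_Y$, and these sections generate $NK_\cX$.

In case (1), $Y_P$ is toroidal, its cones are the cones of $Y$ on which $a$ and $b$ vanish, and its boundary is $D|_{Y_P}$. Since $\psi\ge1$ on the nonzero lattice points of these cones, $Y_P$ is canonical. By Lemma \ref{lem:restriction}, $\cX_P$ is its canonical model, and $\varphi$ restricts to a birational map $Y_P\dashrightarrow\cX_P$. So $\varphi$ is defined and quasi-finite at the generic point of $Y_P$. It is an open immersion there by Zariski's main theorem.

In case (2), there is an admissible curve $S$ through $P$. Namely, take $g_j=\tau_j(P)$ if this is nonzero, and $g_j=s$ otherwise. By Lemma \ref{lem:restriction}, $\cX_S$ is a variety of dimension $d+1$. Thus $\cX_P$, like $Y_P$, has pure dimension $d$. Since $\cX$ is Cohen--Macaulay and $B$ is smooth, the last assertion follows.

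Let $E$ be a component of $\cX_P$, and let $\xi$ be its center on $Y_S$. Choose a section of $NK_\cX$ that does not vanish along $E$, and let $\omega$ be its restriction to $\cX_S$. By Lemma \ref{lem:restriction}, we can compute the order of $\omega$ along $E$ on $Y_S$:
\[
0=N\bigl(A_{Y_S}(E)-1\bigr)+\ord_E(\dv_{Y_S}\omega).
\]
Both terms are nonnegative, so our section generates $NK_Y$ at $\xi$. Hence $\varphi$ is defined at $\xi$ and maps it to the generic point of $E$. As $\dim E=\dim Y_P$, the map $\varphi$ is quasi-finite at $\xi$, and so it is an open immersion there.
\end{proof}

\subsection{Restriction to arithmetic curves}

In mixed characteristic, toroidal varieties are replaced by log regular schemes. Facts (T1), (T2) and (T4) remain true, with ``regular'' in place of ``smooth'', by \cite{Kato,Niz}. For the assertions about $K+\Sigma$, recall the structure theorem \cite[Theorem 3.2]{Kato}. It presents a complete log regular local ring of mixed characteristic as a hypersurface, transverse to the strata, in a completed toric scheme over a Cohen ring. These assertions then follow from the toric case by adjunction.

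\begin{proof}[Proof of Theorem \ref{thm:mixed}]
The proofs of Lemma \ref{lem:charts} and Theorem \ref{thm:universal} involve finitely many varieties and maps. They are defined over a number field $L$, and they extend over $\Lambda=\cO_L[1/M]$ for some integer $M$. We keep the same notation for the extensions. After replacing $M$ by a multiple, we may assume the following.
\begin{enumerate}
\item[(a)] The integer $M$ is divisible by the discriminant of $L$ and by all the integers $q$.
\item[(b)] Each $\oH$ is projective over $\Lambda$ and is covered by the bases $H$ of its charts.
\item[(c)] Each $Y\to B$ is projective and log smooth, with the same cones as before, and it satisfies (T3).
\item[(d)] Each $\cX\to B$ is projective, and the conclusions of Lemma \ref{lem:dense}(2) hold at all points of $\{s=0\}$.
\item[(e)] The line bundles $NK_{Y/B}$ and $NK_{\cX/B}$ extend, and the second is very ample over $B$. Locally on $B$, it is generated by sections whose restrictions to $\cX^*$ extend to sections of $NK_{Y/B}$.
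\end{enumerate}
Here (d) uses the constructibility of these conditions. Put $p_0=M$.

Let $\cO$ and $F$ be as in the theorem, and let $\varpi$ be a uniformizer. By (a) and Hensel's lemma, there is an embedding $\Lambda\to\cO$. As in Lemma \ref{lem:charts}, $F$ is birational over $K$ to the fiber over a $K$-point of one of the open sets $H^*$. By (b), this point extends to an $\cO$-point of the base $H$ of a chart. Write $h_j=u_j\varpi^{\lambda_j}$ with $u_j\in\cO^\times$, and decompose $\lambda_j=\mu_j+q\kappa_j$ as in Lemma \ref{lem:lift}. The units $u_j$ have $q$-th roots in $\cO$. We therefore obtain a morphism
\[
\Spec\cO\longrightarrow B_\mu,\qquad s=\varpi,\quad\tau_j=g_j:=u_j^{1/q}\varpi^{\kappa_j}.
\]
Let $Y_\cO$ and $X=\cX_\cO$ be the two base changes.

We first show that $Y_\cO$ is canonical. Let $B'=B\times_{\bA^1_\Lambda}\Spec\cO$, where $s$ is sent to $\varpi$. This scheme is \'etale over $\bA^e_\cO$, so it is regular, and $\{\varpi\tau_1\cdots\tau_e=0\}$ is a simple normal crossing divisor on it. The morphism $B'\to B$ is strict for the log structures. By (c), $Y_{B'}$ is thus log regular, its cones are cones of $Y$, and its strata are smooth over those of $B'$. Our $\cO$-point is locally defined in $B'$ by the equations $\tau_j=g_j$, and \eqref{eq:admissible} holds. These are the only properties used in Steps 1--3 of the proof of Proposition \ref{prop:simultaneous}. With ``regular'' in place of ``smooth'', those steps show that $Y_\cO$ is normal and canonical. They also show that $Y_{B'}$ is regular at the codimension one points of $Y_\cO$, so $K_{Y_\cO/\cO}$ is the pullback of $K_{Y/B}$.

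We now turn to $X$. By Lemma \ref{lem:dense}(1), applied over an algebraic closure of $K$, its generic fiber is a canonical model birational to $F$ over $K$. It is therefore isomorphic to $F$. By (d), $X$ is flat, projective and Cohen--Macaulay, and it is isomorphic to $Y_\cO$ near every generic point of its special fiber. Hence $X$ is normal, and the pullback of $NK_{\cX/B}$ agrees with $NK_{X/\cO}$ in codimension one. So $NK_{X/\cO}$ is Cartier and very ample.

By (e), this line bundle is generated by pluricanonical forms that are regular on $Y_\cO$. Since $Y_\cO$ is canonical, these forms have no pole along any divisor over $X$. Therefore $X$ is canonical.
\end{proof}

\begin{rem}
The constants $N$, $\delta$ and $p_0$ given by our proofs are not explicit, and we obtain nothing for the primes $p\le p_0$. It would be interesting to find the optimal $N$ for surfaces of small volume.
\end{rem}

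\end{document}
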